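\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{known}{Theorem}
\newtheorem*{repmain}{Theorem \ref{main}}
\newtheorem*{repcor}{Corollary \ref{maincor}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newtheorem*{qu*}{Question}
\newcommand{\F}{\mathbb F_2}
\newcommand{\M}{\mathbb M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\mathsf p}
\newcommand{\HOM}{\mathbb H\mathrm{om}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Unique ultrapower embeddings without amenability]{On non-amenable II$_1$ factors with a unique embedding into their ultrapower}
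\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct continuum many separable non-amenable II$_1$ factors $N$ with the Jung property: all embeddings of $N$ into $N^\cU$ are unitarily conjugate. These factors are self-tracially stable, and the space of embeddings in Popa's cardinality question is a single point for them. Thus the Connes embedding hypothesis cannot be removed from the characterizations of amenability due to Atkinson and Kunnawalkam Elayavalli. The main tool is a finite system of equations that determines, up to unitary conjugacy and a small error, the matrices output by a program, and that can be written down without running the program.
\end{abstract}

\maketitle

Amenability of a tracial von Neumann algebra can be read off from its embeddings into ultraproducts, provided that it embeds into an ultrapower $R^\cU$ of the hyperfinite II$_1$ factor. Following \cite{AKE}, we say that such an algebra \emph{satisfies CEP}. Jung \cite{Jung} proved that a finitely generated algebra satisfying CEP is amenable exactly when its embeddings into $R^\cU$ form one unitary orbit. Ozawa showed in the appendix of \cite{Brown} that the space of orbits is otherwise non-separable. Atkinson and Kunnawalkam Elayavalli extended these results as follows. We write $\HOM(N,M)$ for the space of embeddings of $N$ into $M$ modulo unitary conjugacy.

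\begin{known}[\cite{AKE}]
Let $N$ be a separable tracial von Neumann algebra satisfying CEP, and let $M=\prod_\cU M_k$ be an ultraproduct of II$_1$ factors. Each of the following implies that $N$ is amenable.
\begin{enumerate}
\item $N$ is self-tracially stable: every unital $*$-homomorphism $N\to N^\cU$ lifts to a sequence of unital $*$-homomorphisms $N\to N$.
\item Any two embeddings of $N$ into $M$ are ucp-conjugate: one is carried to the other by a sequence of subtracial ucp maps $M_k\to M_k$.
\item $\HOM(N,M)$ is separable.
\end{enumerate}
\end{known}

Not every algebra satisfies CEP \cite{MIP}, and Popa's question on the size of $\HOM(N,M)$ \cite[\S2.3]{Popa} assumes only that $N$ embeds into $M$. It is natural to ask whether the theorem holds under that assumption alone. A separable II$_1$ factor $N$ has the \emph{Jung property} if $\HOM(N,N^\cU)$ is a single point. Such a factor satisfies all three conditions with $M=N^\cU$, so removing CEP from any one of them would answer the following question affirmatively.

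\begin{qu*}[{\cite[Question 3.3.12]{AGKE}}]
Is $R$ the only separable II$_1$ factor with the Jung property?
\end{qu*}

Atkinson, Goldbring and Kunnawalkam Elayavalli \cite{AGKE} found a non-amenable factor whose embeddings into its ultrapower are conjugate by \emph{automorphisms}, assuming the continuum hypothesis. Goldbring \cite{Gol} showed that the enforceable factor would have the Jung property if it existed. Peterson \cite{Pet} lists the question as open and observes that a Jung factor which is elementarily equivalent to its tensor square must be $R$. We answer the question in the negative.

\begin{repmain}
For every finitely generated residually finite group $G$, there is a separable McDuff II$_1$ factor $N\supset L(G)$ with the Jung property.
\end{repmain}

\begin{repcor}
There are continuum many non-isomorphic separable non-amenable II$_1$ factors $N$ such that $N$ is self-tracially stable, any two embeddings of $N$ into $N^\cU$ are ucp-conjugate, and $\HOM(N,N^\cU)$ is a single point.
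\end{repcor}

The proof rests on a uniqueness theorem inside $R$ (Theorem \ref{test}). From a program that outputs matrices of a certain kind, we compute a finite system of equations and a tolerance. If the program halts, every approximate solution in $R$ is close to a unitary conjugate of its output. The auxiliary variables of the system take values of the same kind, so they can be tested in turn. In \S\ref{model} we apply this to a program that never halts, but for which the axioms of the halting case are consistent. This gives an infinite system with a unique solution in some II$_1$ factor. In \S\ref{jung} we adjoin conjugating unitaries to that solution without destroying uniqueness.

The one recent result that we use is the internality theorem of Alekseev, Liu and Thom \cite{ALT}. Two new proofs of $\mathrm{MIP}^*=\mathrm{RE}$ also build on it, and they are the closest earlier work on the technical side. Fu, Yu, Zhang and Zhao \cite[\S3.6]{FYZZ} recover a finite algebra from an approximate representation by correcting and then clustering commuting signs. Section \ref{modules} is a variant of their argument, which has a sofic antecedent in \cite{KT}. Placing the signs in the center of an auxiliary group appears in work of Fu, Qin, Xu and Yao \cite{FQXY}. Those papers show that an approximate solution forces a program to halt, whereas we need to identify the solution. The passage from computability to non-embeddable models follows Goldbring and Hart \cite{GH}, and our self-referential program is modeled on Kripke's \cite{Kri}.

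\section{Preliminaries}

Embeddings are unital and trace-preserving, and $\cU$ is a free ultrafilter on $\mathbb N$. A \emph{$\delta$-solution} of a system of $*$-polynomial equations is a tuple of unitaries satisfying each equation up to $\delta$ in $\|\cdot\|_2$. A \emph{solution} is a $0$-solution. Constants in $O(\cdot)$ are absolute. When a parameter $\varepsilon$ is in play, $x\approx y$ means $\|x-y\|_2=O(\varepsilon)$.

\subsection{Groups with property (T)}

Let $A=\F\langle t_1,t_2,t_3\rangle$ be the free algebra over the field with two elements. For $r,l\ge0$ and $m\geq3$, let $E(r,m,l)$ be the group of matrices over $A$ of the form
\[\begin{pmatrix}1_r&*&*\\0&g&*\\0&0&1_l\end{pmatrix},\qquad g\in\EL_m(A).\]
Its \emph{generators} are the elementary matrices $e_{ij}(t)$ that it contains, with $t\in\{1,t_1,t_2,t_3\}$. Its word problem is solvable. If $W$ is a left $A$-module and $u\in W$, then $E(0,m,1)=A^m\rtimes\EL_m(A)$ acts affinely on $W^m$, with $\xi\in A^m$ translating by $\xi u$.

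\begin{lem}\label{T}
There is an integer $\kappa$, bounded by a polynomial in $r+m+l$, such that every vector $\xi$ in a unitary representation of $E(r,m,l)$ satisfies
\[\operatorname{dist}(\xi,\text{invariant vectors})\le\sup_g\|g\xi-\xi\|\le\kappa\max_s\|s\xi-\xi\|,\]
where $s$ runs over the generators.
\end{lem}

\begin{proof}
The vector of least norm in the closed convex hull of the orbit is invariant, which gives the first inequality. By \cite[Theorem 1.1]{EJ}, $\EL_m(A)$ has Kazhdan constant at least $c/\sqrt m$ for an absolute $c>0$. Using $e_{ij}(ab)=[e_{ik}(a),e_{kj}(b)]$ at most twice, each elementary matrix in $E(r,m,l)$ is a product of at most ten generators and elements of $\EL_m(A)$. Every group element is a product of an element of $\EL_m(A)$ and at most $(r+m+l)^2$ elementary matrices.
\end{proof}

The next lemma is the usual spectral measure argument for relative property (T).

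\begin{lem}\label{compare}
Let $W=Au$ be a finite module, and let $\sigma,\sigma'$ be unitary representations of $W^m$ in a tracial von Neumann algebra. Suppose that for each generator $s$ of $\EL_m(A)$ there is a unitary $y_s$ with
\[\|y_s\sigma(z)y_s^*-\sigma(sz)\|_2\le\varepsilon,\qquad\|y_s\sigma'(z)y_s^*-\sigma'(sz)\|_2\le\varepsilon\qquad(z\in W^m).\]
If $\|\sigma(z)-\sigma'(z)\|_2\le\varepsilon$ for the translation vectors $z$ of the generators of $E(0,m,1)$, then $\|\sigma(z)-\sigma'(z)\|_2\le2\kappa\varepsilon$ for all $z$.
\end{lem}

\begin{proof}
For a character $\chi$ of $W^m$, put $\xi(\chi)=\|\mathbb E_z\chi(z)\sigma(z)\sigma'(z)^*\|_2$. This is the norm of the $\chi$-component of $1$ for the representation $x\mapsto\sigma(z)x\sigma'(z)^*$. Hence, for the natural representation of $E(0,m,1)$ on $\ell^2$ of the dual group, $\|z\xi-\xi\|=\|\sigma(z)-\sigma'(z)\|_2$. Parseval's identity gives $\|s\xi-\xi\|\le2\varepsilon$. Apply Lemma \ref{T}.
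\end{proof}

\subsection{Stability and internality}

\begin{thm}[\cite{DOT}]\label{stab}
If $f$ is a map from a finite group to the unitary group of $R$ and $\|f(g)f(h)-f(gh)\|_2\le\varepsilon$ for all $g,h$, then there is a unitary representation $\sigma$ in $R$ with $\sigma(g)\approx f(g)$ for all $g$.
\end{thm}

In \cite{DOT}, $\sigma$ lives in an amplification of $R$ by $1+O(\varepsilon^2)$. The commutant of a finite group in a II$_1$ factor is diffuse, so one can cut $\sigma$ down or add a trivial summand to obtain the form above.

\begin{thm}[{\cite[Theorem B]{ALT}}]\label{internal}
If $\pi$ is a unitary representation of a group with property (T) in a tracial matrix ultraproduct $\prod_\cU\M_{D_k}$, then its relative commutant equals $\prod_\cU B_k$ for some unital $*$-subalgebras $B_k\subset\M_{D_k}$.
\end{thm}

\subsection{Continuous logic}

We use the language of tracial von Neumann algebras \cite{FHS}, with countably many constants. Tracial von Neumann algebras and II$_1$ factors have computable lists of axioms, and ultraproducts over $\cU$ are countably saturated. The completeness theorem \cite{BP} has the following consequence, used similarly in \cite{GH}: \emph{there is an algorithm which, given a computable enumeration of axioms, halts exactly when they have no model, and then returns a finite subset with no model.}

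\begin{lem}\label{long}
Given a word $g$ in the generators of $E(r,m,l)$ and a rational $\varepsilon>0$, one can compute finitely many relators and $\delta>0$ such that every $\delta$-solution $x$ of these relators, in any tracial von Neumann algebra, satisfies
\[\|[x(g),y]\|_2\le\kappa\max_s\|[x_s,y]\|_2+\varepsilon\qquad\text{whenever }\|y\|\le1.\]
\end{lem}

\begin{proof}
Consider the axioms stating that every relator holds within $1/k$, for every $k$, and that the reverse inequality holds for a contraction $y$. They have no model by Lemma \ref{T}. Search for a finite subset with no model.
\end{proof}

\section{Finite modules from approximate representations}\label{modules}

Fix a large integer $n$, to be specified in Lemma \ref{blr}, and number coordinates $0,\dots,2n+1$. Let $K=E(n+1,n,1)$. Let $P=E(1,n,0)$ act on the coordinates $0,\dots,n$, and put
\[\Lambda=K\rtimes P\subset\GL_{2n+2}(A).\]
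This group has property (T). For $\xi\in A^{2n+1}$, let $[\xi]\in K$ be the identity matrix with its last column replaced by $(\xi,1)$. If $\xi\in A^{n+1}$, then $[\xi]$ is central in $K$, and $g[\xi]g^{-1}=[g\xi]$ for $g\in P$. We write $\F^n$ for the span of the basis vectors $e_1,\dots,e_n$, so that $\GL_n(\F)\subset P$. The matrices $e_{ij}(a)\in P$ with $j\ge2$ generate a subgroup $P_1=E(2,n-1,0)$.

Suppose that $P$ acts ergodically on a probability space $(Y,\mu)$, preserving $\mu$. For measurable $f\colon Y\to\F$, put $|f|=\mu(f\neq0)$. Let $\cL$ be the set of functions $\Phi(e_1)$, where $\Phi$ is an additive $P$-equivariant map from $A^{n+1}$ to such functions modulo null sets. Fix $g',g''\in\GL_n(\F)$ with $g'e_1=e_2$ and $g''e_1=e_1+e_2$, and put
\[D(f)=|f+g'f+g''f|+\max_s|sf+f|,\]
where $s$ runs over the generators of $P_1$.

\begin{lem}\label{blr}
If $n$ is large enough, the following hold for every such action.
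\begin{enumerate}
\item $f\in\cL$ if and only if $D(f)=0$, and then $f$ determines $\Phi$.
\item For every $f$ there is $f'\in\cL$ with $|f+f'|=O(D(f))$.
\item $|f|\ge1/4$ for every nonzero $f\in\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $P_1$ fixes $f$. For $0\ne v\in\F^n$, put $f_v=gf$, where $g\in\GL_n(\F)$ and $ge_1=v$. This does not depend on $g$. Put $f_0=0$. If $a\in A$, $w\in\F^{n+1}$, and a functional $\ell$ on $\F^{n+1}$ vanishes at $e_0,v,w$, then
\begin{equation}\label{fix}
1+a\,w\otimes\ell\quad\text{fixes }f_v.
\end{equation}
Indeed, conjugating by $\GL_n(\F)$ reduces this to $v=e_1$ and $\ell=e_2^*$, where the matrix lies in $P_1$. In particular, $e_{ij}(a)$ fixes $f_v$ when $v_j=0$.

(1) Let $D(f)=0$, so that $v\mapsto f_v$ is additive. We are forced to define
\[\Phi(e_ia)=e_{ij}(a)f_{e_j}+f_{e_j}\qquad(j\geq1,\ j\ne i).\]
This is independent of $j$, since $e_{ij}(a)e_{ik}(a)$ fixes $f_{e_j}+f_{e_k}$ by \eqref{fix}. Choosing $j\notin\{i,k,l\}$ shows that $e_{kl}(b)$ fixes $\Phi(e_ia)$ when $l\ne i$. It follows that $\Phi(e_ia)$ is additive in $a$. The identity $e_{ki}(b)e_{ij}(a)=e_{kj}(ba)e_{ij}(a)e_{ki}(b)$ then gives
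\[e_{ki}(b)\Phi(e_ia)=\Phi(e_ia)+\Phi(e_kba).\]
So the additive extension of $\Phi$ is equivariant, and $\Phi(e_1)=f$. The converse is clear.

(2) Let $\kappa$ work in Lemma \ref{T} for both $P$ and $P_1$. Taking the sign of the $P_1$-invariant function nearest to $(-1)^f$ changes $f$ on a set of measure at most $4\kappa^2\max_s|sf+f|$. We may therefore assume that $P_1$ fixes $f$ and that $\eta=D(f)\le1/200$.

Let $b_y(v,w)$ be the indicator of $f_{v+w}(y)\ne f_v(y)+f_w(y)$. Let $\beta(y)$ be its average over $v,w\in\F^n$, so $\int\beta\le\eta$. For a functional $\ell\ne0$, let $\beta_\ell(y)$ be its average over $v,w\in\ker\ell$. In terms of Fourier coefficients,
\[\beta_\ell(y)-\beta(y)=\hat b_y(\ell,0)+\hat b_y(0,\ell)+\hat b_y(\ell,\ell).\]
Parseval's identity and symmetry under $\GL_n(\F)$ give $\|\beta_\ell-\beta\|_2^2\le3\eta/(2^n-1)$. Since $e_{ij}(t)$ fixes $\beta_{e_j^*}$, Lemma \ref{T} and ergodicity bound the variance of $\beta$ by $12\kappa^2\eta/(2^n-1)$. Thus $B=\{\beta>1/100\}$ has measure $O(\kappa^22^{-n}\eta)$.

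By the linearity test \cite{BCHKS}, a Boolean function that fails additivity on a fraction $\beta$ of pairs is within $\beta$ of a linear function. For $y\notin B$, let $L_y$ be the unique linear functional within $\beta(y)$ of $v\mapsto f_v(y)$. Put $L_y=0$ on $B$, and let $f'(y)=L_y(e_1)$. By symmetry,
\[f'+g'f'+g''f'=0,\qquad|f+f'|\le2\eta+2\mu(B).\]
Let $s=e_{ij}(t)$ with $j\ge2$. If $y$ and $s^{-1}y$ lie outside $B$, then $L_y$ and $L_{s^{-1}y}$ agree on at least $96\%$ of $\ker e_j^*$, hence on all of it. So $|sf'+f'|\le2\mu(B)$. As above, there is a $P_1$-fixed $f''$ with $|f'+f''|=O(\kappa^42^{-n}\eta)$. Since $\kappa$ is polynomial in $n$, for large $n$ we get $D(f'')\le\eta/2$ and $|f+f''|\le3\eta$. Iterate and pass to the limit.

(3) For $f\in\cL$, the map $L_y\colon v\mapsto f_v(y)$ is linear. It is uniformly distributed over the nonzero functionals on the set $B$ where it is nonzero, so $|f|\ge\mu(B)/2$. If $s=e_{ij}(t)$ and exactly one of $L_y,L_{s^{-1}y}$ vanishes, then the other is $e_j^*$. Hence $\mu(B\triangle sB)\le2\mu(B)/(2^n-1)$, and Lemma \ref{T} gives
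\[\mu(B)(1-\mu(B))\le2\kappa^2\mu(B)/(2^n-1).\]
For large $n$ this forces $\mu(B)=0$ or $\mu(B)\ge1/2$.
\end{proof}

We now fix $n$. Identifying $f$ with $\Phi$ makes $\cL$ a left $A$-module, with $(a\Phi)(\xi)=\Phi(\xi a)$. The map
\begin{equation}\label{theta}
\theta(\Phi_0,\dots,\Phi_n)=\textstyle\sum_i\Phi_i(e_i)
\end{equation}
on $\cL^{n+1}$ is additive and $P$-equivariant. By the proof of (1), both $\theta$ and the action of each $a\in A$ are given by fixed finite sums of translates.

\begin{prop}\label{finite}
For every $\varepsilon>0$ there are finitely many relators of $\Lambda$ and $\delta>0$ with the following property. For every $\delta$-solution $x$ in $R$, there are a finite partition of unity $(q_j)$ by projections, finite $A$-modules $W_j$, unitary representations $\rho_j$ of $W_j^{n+1}$ in $q_jRq_j$, and $u\in W=\bigoplus W_j$, such that $\rho=\bigoplus\rho_j$ satisfies:
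\begin{enumerate}
\item $\|x_s\rho(z)x_s^*-\rho(sz)\|_2\le\varepsilon$ for all generators $s$ of $P$ and all $z\in W^{n+1}$;
\item $\|x_{[e_1]}-\rho(e_1u)\|_2\le\varepsilon$;
\item $\tau(\rho_j(e_1w))\le\frac34\tau(q_j)$ for $0\ne w\in W_j$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1.} Suppose that unitary tuples $x^{(k)}$ in $\M_{D_k}\subset R$ define a representation $\pi$ of $\Lambda$ in $M=\prod_\cU\M_{D_k}$ with trivial relative commutant. We show that for $\cU$-most $k$ the conclusion holds for $x^{(k)}$, with a single block.

By Theorem \ref{internal}, $\pi(K)'\cap M=\prod_\cU B_k$. Averaging over the unitary groups of the $B_k$ shows that its center is $Z=\prod_\cU Z_k$, where $Z_k$ is the center of $B_k$. The group $P$ acts on $Z$, and the action is ergodic because fixed elements commute with $\pi(\Lambda)$. We identify self-adjoint unitaries with $\F$-valued functions, so that $|f+f'|=\|f-f'\|_2^2/4$. Lemma \ref{blr} applies to each separable invariant subalgebra of $Z$, and hence to $Z$. Note that $u=\pi([e_1])$ belongs to $\cL$, since $\pi([\xi])\in Z$ for $\xi\in A^{n+1}$.

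Define $d_k$ on the finite set of self-adjoint unitaries of $Z_k$ by the formula for $D$, using $x^{(k)}$. Choose $\eta>0$ so that $D(f)\le\eta$ puts $f$ within $1/100$ of $\cL$. By Lemma \ref{blr}(3), for $\cU$-most $k$ any two elements of $\{d_k\le\eta\}$ satisfy $|f+f'|<1/20$ or $|f+f'|>1/5$. The first condition is therefore an equivalence relation. Let $\cL_k$ consist of one minimizer of $d_k$ from each class.

The set-theoretic ultraproduct of the $\cL_k$ maps bijectively onto $\cL$. Indeed, if $f_k\in\cL_k$, then $(f_k)_\cU$ is within $1/100$ of some $f'\in\cL$. Lifts of $f'$ lie in the classes of the $f_k$, so minimality gives $D((f_k)_\cU)=0$. Injectivity and surjectivity follow from the separation of the classes and of the points of $\cL$.

Define addition and the actions of $t_1,t_2,t_3$ on $\cL_k$ by evaluating the corresponding formulas for $\cL$ and taking a nearest point of $\cL_k$. The ultraproduct of these structures is the module $\cL$. By \L o\'s's theorem, $\cL_k$ is an $A$-module for $\cU$-most $k$. The formula \eqref{theta} defines maps $\theta_k$ from $\cL_k^{n+1}$ to the unitary group. They are asymptotically multiplicative and equivariant, uniformly in their arguments, since every sequence of arguments represents an element of $\cL^{n+1}$. Theorem \ref{stab} replaces them by representations. Now (1) and (2) hold, and (3) holds because nonzero elements of $\cL$ have trace at most $1/2$.

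\textbf{Step 2.} If the proposition fails, there is a sequence of counterexamples $x^{(k)}$ on which every relator tends to $1$. After a perturbation tending to zero, $x^{(k)}$ lies in a matrix subalgebra $\M_{D_k}\subset R$. Write the commutant of the limit representation as $\prod_\cU B_k$, and let $(q_{k,j})_j$ be a partition of unity by minimal projections of $B_k$. Averaging over the unitaries $\sum_j\pm q_{k,j}$ shows that, after another such perturbation, $x^{(k)}=\bigoplus_jx^{(k,j)}$ with unitary blocks.

Enumerate the relators as $r_1,r_2,\dots$. Using the normalized trace of each block, put
\[\gamma_{k,j}=\sum_i2^{-i}\|r_i(x^{(k,j)})-1\|_2^2+\max_y\Big(\|y\|_2^2-C\sum_s\|[x_s^{(k,j)},y]\|_2^2\Big).\]
Here $y$ runs over the contractions of trace zero in the block, and $C^{-1/2}$ is a Kazhdan constant for $\Lambda$. A direct sum of such elements $y$ is orthogonal to $B_k$, by minimality of the $q_{k,j}$. Property (T) therefore gives $\sum_j\tau(q_{k,j})\gamma_{k,j}\to0$ along $\cU$.

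Call a block bad if the conclusion, with one block and with $\varepsilon/2$, fails for it. If the total trace of the bad blocks did not tend to zero, we could choose bad blocks $j(k)$ with $\gamma_{k,j(k)}\to0$. These would contradict Step 1. Taking $W_j=0$ on the bad blocks now gives the conclusion for $\cU$-most of the original tuples, a contradiction.
\end{proof}

This proof gives no bound on $\delta$. We use the proposition for only one value of $\varepsilon$, so its relators and a rational $\delta$ can be built into the algorithms below.

\section{Testing the output of a program}

\subsection{Two groups of matrices}

Write $R=\bigotimes_{\mathbb N}\M_2$, and identify the first $d$ factors with $B(\ell^2(\F^d))$. For $f\colon\F^d\to\F$, let $Z(f)$ be multiplication by $(-1)^f$. Let $X(f)$ be its conjugate by the Hadamard matrix $H^{\otimes d}$. As $d$ varies, define:
\begin{itemize}
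\item $\cG_Z$, the group generated by the $Z(f)$ and the affine permutations of $\F^d$;
\item $\cG_X$, the group obtained from $\cG_Z$ by Hadamard conjugation;
\item $\cG_0\subset\cG_Z\cap\cG_X$, the group generated by the affine permutations and the $Z(f)$ with $f$ affine.
\end{itemize}
All these matrices have rational entries. A \emph{controlled translation} is a permutation of $\F^d$ that adds to one block of coordinates a function of the remaining coordinates.

\begin{lem}\label{bounded}
There is an absolute even integer $L$ such that each of the following is a product $Z(f_1)X(f_2)\cdots Z(f_{L-1})X(f_L)$: a controlled translation, an element of $\cG_Z\cup\cG_X$, and the Hadamard matrix on two blocks of equal size.
\end{lem}

\begin{proof}
Let $\beta,\beta'$ be disjoint blocks of equal size. A two-qubit computation shows that $J=Z(\beta\cdot\beta')X(\beta\cdot\beta')Z(\beta\cdot\beta')$ interchanges the blocks and applies the Hadamard matrix to both. If $\beta'$ is an unused block, the controlled translation $\beta\mapsto\beta+f(\alpha)$ equals $JZ(\beta'\cdot f(\alpha))J$.

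For $d\ge3$, every $g\in\GL_d(\F)$ is a commutator \cite{Tho}. So $\operatorname{diag}(g,1)$ is a product of three matrices $\operatorname{diag}(h,h^{-1})$, each of which is a product of six block elementary matrices. This handles linear permutations, hence $\cG_Z$ and the Hadamard matrix on two blocks. Hadamard conjugation handles $\cG_X$.
\end{proof}

\subsection{Programs and modules}

We encode counter machines in finitely presented algebras. Such encodings are classical, but we need control of the output in every finite module. Let $v_0,\dots,v_{m-1}$ be the standard basis of $\F^m$.

\begin{lem}\label{machine}
From a program $\p$ and an integer $h$ one can compute finite sets $I,J\subset A$ and elements $a_1,\dots,a_h\in A$ such that the following hold whenever $\p$ halts and outputs $g_1,\dots,g_h\in M_m(\F)$.
\begin{enumerate}
\item If $W$ is a finite module, $u\in W$, $IW=0$ and $Ju=0$, then there is a linear map $\varphi\colon\F^m\to Au$ with $\varphi(v_0)=u$ and $a_i\varphi=\varphi g_i$.
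\item There are such $W,u$ and a linear map $\psi\colon W\to\F^m$ with $\psi(u)=v_0$ and $\psi a_i=g_i\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
A counter machine has finitely many registers holding nonnegative integers, and finitely many states. A state accepts, rejects, increments a register, or tests a register and decrements it if it is nonzero. These machines can run any program \cite{Min}. So we can build one with states $\alpha,\beta_1,\dots,\beta_h,\omega$ that behave as follows if $\p$ halts. Unlisted registers are zero.
\begin{itemize}
\item From $\alpha$ with contents $(l)$, where $l<m$, it accepts with $(l,m-1)$. It accepts no other contents.
\item From $\beta_i$ with contents $(l,k)$, where $l,k<m$, it accepts with $(k)$ if $(g_i)_{kl}=1$, and rejects otherwise.
\item From $\omega$ with empty registers, it accepts with empty registers. On the way, some register exceeds every value occurring in the runs above with $l,k<m$.
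\end{itemize}

We first allow any finite number of algebra generators. Take $z$, and $s_j,s_j^{-1},d_j,w_j$ for each register $j$. Require that $z$ commute with these, that generators for different registers commute, and that $s_j,s_j^{-1}$ be inverse. With $n_j=w_j(d_j-1)$, impose
\[d_js_j=zs_jd_j,\qquad w_jd_j=d_jw_j,\qquad n_j(d_j-1)=d_j-1.\]
Then $n_j$ is an idempotent that fixes the range of $d_j-1$ and kills its generalized kernel. Add a generator $f_q$ for each state $q$. For the four kinds of state, with successors $q',q''$, impose respectively
\[f_q=1,\qquad f_q=0,\qquad f_q=f_{q'}n_js_j,\qquad f_q=f_{q'}(1-n_j)+f_{q''}s_j^{-1}n_j.\]
Finally, add a generator $S$ with $S=1+Ss_2^{-1}n_2$. These relations form $I$. Let $J$ consist of the $d_j-1$ and $f_\omega-1$, and put $a_i=f_{\beta_i}Sf_\alpha$.

(1) Decompose $u=\sum u_\lambda$ into its nonzero primary components in the module $\F[z]u$. Fix a component, and let $\nu$ be the multiplicative order of a corresponding eigenvalue of $z$, with $\nu=\infty$ for the eigenvalue $0$. For register contents $x$, put $\langle x\rangle=\prod_js_j^{x_j}u_\lambda$. Since $d_j\langle x\rangle=z^{x_j}\langle x\rangle$, the idempotent $n_j$ fixes $\langle x\rangle$ when $0<x_j<\nu$, and kills it when $x_j\in\{0,\nu\}$.

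Consider a terminating run from $(q,x)$, with all $x_j<\nu$. By induction on its length, $f_q\langle x\rangle=\langle x'\rangle$ if it accepts with $x'$ and no register reaches $\nu$. Otherwise $f_q\langle x\rangle=0$. In particular, $f_\omega u_\lambda\in\{u_\lambda,0\}$. As $f_\omega u=u$, the first case holds for every component. So no register reaches $\nu$ in any of the specified runs. Since $S\langle l,m-1\rangle=\sum_{k<m}\langle l,k\rangle$, summing over components gives
\[a_is_1^lu=\textstyle\sum_k(g_i)_{kl}s_1^ku\qquad(l<m).\]
Set $\varphi(v_l)=s_1^lu$.

(2) Choose an odd $\nu$ exceeding every value in the specified runs, and a finite field $\mathbb K$ of characteristic two with an element $\lambda$ of order $\nu$. Let $W$ have a $\mathbb K$-basis $\langle x\rangle$ indexed by contents with $0\le x_j<\nu$, and let $u=\langle0\rangle$. Let $z$ act by $\lambda$, let $s_j$ increment $x_j$ modulo $\nu$, and let $d_j$ multiply $\langle x\rangle$ by $\lambda^{x_j}$. Let $w_j$ invert $d_j-1$ where $x_j\ne0$ and vanish elsewhere. Define $S$ by its recursion. Put $f_q\langle x\rangle=\langle x'\rangle$ if the run accepts with $x'$ without reaching $\nu$, and $f_q\langle x\rangle=0$ otherwise. All relations hold. Choose an $\F$-linear $\ell\colon\mathbb K\to\F$ with $\ell(1)=1$. Let $\psi(c\langle l\rangle)=\ell(c)v_l$ for $l<m$, and let $\psi$ vanish on the other basis lines.

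It remains to reduce to three generators. If there are $r$ generators, replace the $j$th by $t_1t_2^jt_3t_2^{r-j}t_1$, and replace the unit by $t_1$. Add $t_1^2-t_1$ to $I$ and $t_1-1$ to $J$. In (1), apply the argument to $t_1W$. In (2), replace $W$ by $W^r$. Let $t_1$ project onto one summand, let $t_2$ shift cyclically, and let $t_3$ act diagonally by the old generators.
\end{proof}

\subsection{Testing abelian representations}

\begin{prop}\label{abelian}
Fix a rational $\varepsilon>0$. There is an algorithm that takes $\p$ and $h$, and returns $\delta>0$ and a finite system of group equations in variables $y_1,\dots,y_h,w_1,\dots,w_h,(x_s)$. If $\p$ halts and outputs $g_1,\dots,g_h\in\GL_m(\F)$ and $f_1,\dots,f_h\in\F^m$, then the following hold.
\begin{enumerate}
\item For every $\delta$-solution in $R$ there is a unitary representation $\pi$ of $\F^m$ in $R$ with $w_i\approx\pi(f_i)$ and $y_i\pi(f)y_i^*\approx\pi(g_if)$ for all $i$ and $f$.
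\item Suppose that $\F^m$ is a space of functions on $\Omega=\F^d$, and that $g_if=f\circ\gamma_i^{-1}$ for permutations $\gamma_i$ of $\Omega$. Then there is a solution with $y_i=\gamma_i$ and $w_i=Z(f_i)$, in which each $x_s$ is a controlled translation or some $Z(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{machine} to the $g_i$ and to matrices sending $v_0$ to the $f_i$. Call the resulting elements $a_i$ and $b_i$. Let $B\subset A$ be the finite set consisting of these, of $1,t_1,t_2,t_3$, and of the $\F$-spans of $I$ and $J$. Fix a word $x(g)$ for each $g\in\Lambda$, using generators of $P$ when $g\in P$. Impose the following equations, and take $\delta\le\varepsilon$ small enough for Proposition \ref{finite} and Lemma \ref{long}.
\begin{enumerate}
\item[(a)] The relators from Proposition \ref{finite}, and those from Lemma \ref{long} for all $e_{ij}(a)\in P$ with $a\in B$. Also the relators $[e_ia]=e_{ij}(a)[e_j]e_{ij}(a)^{-1}[e_j]$ for these elements.
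\item[(b)] $x(e_{12}(a))=1$ for $a\in\operatorname{span}I$, and $x([e_1a])=1$ for $a\in\operatorname{span}J$.
\item[(c)] $y_i$ commutes with the generators of $A^n\rtimes\EL_n(A)\subset\Lambda$ on the coordinates $1,\dots,n$. Moreover, $y_ix(e_{01}(1))y_i^*=x(e_{01}(a_i))$ and $w_i=x([e_0b_i])$.
\end{enumerate}

(1) Take $W,u,\rho$ from Proposition \ref{finite}. Write $1_z$ for the rank one projection at $z$. Apply Lemma \ref{long} in $R\otimes B(\ell^2(W^{n+1}))$ to the unitaries $x_s\otimes s$ and to $\sum_z\rho(z)\otimes1_z$. For $g=e_{ij}(a)$ with $a\in B$, we obtain
\begin{equation}\label{equiv}
x(g)\rho(z)x(g)^*\approx\rho(gz)
\end{equation}
on average over $z$. The error is a subadditive function of $z$, so its maximum is at most twice its average. Thus \eqref{equiv} holds for every $z$. The last relators in (a), first with $j=1$ and then with $j=2$, give $x([e_ia])\approx\rho(e_iau)$ for $0\le i\le n$ and $a\in B$. These errors do not depend on the lengths of the words.

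By (b) and \eqref{equiv}, $\rho(e_1aw)\approx1$ for all $a\in\operatorname{span}I$ and $w\in W$. If $IW_j\ne0$, then for random $a,w$ the $j$th component of $aw$ is nonzero with probability at least $1/4$. By Proposition \ref{finite}(3), these blocks have total trace $O(\varepsilon^2)$. The same holds for the blocks on which $Ju\ne0$. Replace $W_j$ by $0$ on all these blocks. This preserves our estimates, and Lemma \ref{machine}(1) now supplies $\varphi$.

Put $\pi(f)=\rho(e_0\varphi(f))$. Then $w_i\approx\rho(e_0b_iu)=\pi(f_i)$. By (c), Lemma \ref{compare} applies to the restrictions of $\rho$ and $y_i\rho y_i^*$ to $(Au)^n$. Hence $y_i\rho(e_1w)y_i^*\approx\rho(e_1w)$ for all $w\in Au$. Conjugating
\[\rho(e_0w)\approx x(e_{01}(1))\rho(e_1w)x(e_{01}(1))^*\rho(e_1w)\]
by $y_i$, and using (c) and \eqref{equiv}, gives $y_i\rho(e_0w)y_i^*\approx\rho(e_0a_iw)$. Take $w=\varphi(f)$.

(2) Take $W,u,\psi$ from Lemma \ref{machine}(2). Write $\Lambda=A^{2n+1}\rtimes\Lambda_0$, where $\Lambda_0$ is the linear part. Represent $\Lambda$ on $\ell^2$ of the space of functionals $\chi=(\chi_0,\dots,\chi_{2n})$ on $W^{2n+1}$. The element $[\xi]$ multiplies by $(-1)^{\chi(\xi u)}$, and $\Lambda_0$ acts by the dual permutations. Explicitly, $e_{ij}(a)\in\Lambda_0$ adds $\chi_i\circ a$ to $\chi_j$. Here $j\geq1$, so $\chi_0$ is preserved.

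Take the direct sum, over $\omega\in\Omega$, of the subrepresentations on which $\chi_0(w)=\psi(w)(\omega)$. It acts on $\ell^2(\Omega\times(W^*)^{2n})$, and its generators have the required form. Equations (a) and (b) hold. The group $A^n\rtimes\EL_n(A)$ does not involve the coordinate $\omega$, so it commutes with $\gamma_i$. The remaining equations in (c) follow from $\psi a_i=g_i\psi$ and $\psi(b_iu)=f_i$.
\end{proof}

\subsection{Testing matrices}

\begin{thm}\label{test}
There is an algorithm that takes a program $\p$ and an integer $k$, and returns a rational $\delta>0$ and a finite system $\Sigma$ of $*$-polynomial equations over $\mathbb Z$ in variables $a_1,\dots,a_k,b_1,\dots,b_l$. If $\p$ halts and outputs $c_1,\dots,c_k\in\cG_Z\cup\cG_X$, then the following hold.
\begin{enumerate}
\item $\Sigma$ has a solution with $a_i=c_i$, with $b_j\in\cG_Z$ for odd $j$, and with $b_j\in\cG_X$ for even $j$.
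\item For every $\delta$-solution in $R$ there is a unitary $u\in R$ with $\|a_i-uc_iu^*\|_2\le1/10$ for all $i$.
\end{enumerate}
\end{thm}

\begin{proof}
A program can find the factorizations of Lemma \ref{bounded} by search. It therefore suffices to treat outputs $Z(f_i),X(f_i)$, tested by variables $Z_i,X_i$, with error $O(\varepsilon)$ in (2). We then fix $\varepsilon$ so that this error is at most $1/(20L)$, and add equations expressing the $a_i$ as products. For (1), it suffices that the auxiliary variables take values covered by Lemma \ref{bounded}, since each can be replaced by a product of $L$ new variables.

We may assume that the $f_i$ are functions on $V=\F^{3r}$, with $r\ge3$. Let $\mathcal A$ be the space of functions of $(\alpha,\beta)\in V\times V$ that are affine in $\beta$. We use two actions of $E(0,3,1)$ on $V\times V$ that preserve $\mathcal A$.

For the first, map $A$ onto $M_r(\F)$ by sending $t_1$ to the cyclic shift, $t_2$ to a diagonal matrix unit, and $t_3$ to $0$. The module $\F^r$, with a nonzero vector, gives an action on $\alpha$ whose image is the affine group $\mathrm{Aff}(V)$. For the second, keep $t_1,t_2$ and send $t_3$ to an injective function of $\alpha$ with values in $M_r(\F)$. This maps $A$ onto $M_r(\F)^V$. It gives an action on $\beta$, depending on $\alpha$, whose image is $\mathrm{Aff}(V)^V$.

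Apply Proposition \ref{abelian} to the following data on $\mathcal A$. The transformations are the generators in both actions, and the inverse transposes $s^{-T}$ of the linear generators in the first action. All are controlled translations. The functions are the $f_i(\alpha)$, the constant $1$, the functions
\[f'=\alpha_1\beta_1,\qquad f''=(1+\alpha_1)\beta_1,\]
and $\ell_v=v\cdot\alpha$ for the translation vectors $v$ of the generators in the first action. The number of these data is known without running $\p$. Index the variables $y,w$ by the data. Add a variable $h$ and the equations
\begin{gather*}
w_1=-1,\qquad(1-w_{f'})(1-w_{f''})=0,\qquad Z_i=w_{f_i},\qquad X_i=hw_{f_i}h^*,\\
y_s=hy_{s^{-T}}h^*,\qquad y_v=hw_{\ell_v}h^*.
\end{gather*}
Here $s$ and $v$ run over the linear and translation generators in the first action. Proposition \ref{abelian}(2) proves (1), with $h$ the Hadamard matrix on $\alpha$ and on an unused block.

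For (2), take a $\delta$-solution, where $\delta\le\varepsilon$, and the representation $\pi$ of $\mathcal A$ given by Proposition \ref{abelian}(1).

\textbf{Step 1: diagonal projections.} Let $\nu$ be the spectral measure of $\pi$ on the dual $\mathcal A^*$. As in Lemma \ref{compare}, $\sqrt\nu$ is $O(\varepsilon)$-invariant under the generators in both actions. By Lemma \ref{T}, it is $O(\varepsilon)$-invariant under every element of either image group. The set
\[B=\{\chi:\chi(f')=\chi(f'')=1\}\]
has measure $O(\varepsilon^2)$. So does $g^{-1}B$, whenever $g$ is a product of one element from each group.

Write $\chi=(\chi_\alpha)_{\alpha\in V}$, where $\chi_\alpha$ is a functional on the affine functions of $\beta$. Suppose that two of the $\chi_\alpha$ are nonzero. A random element of $\mathrm{Aff}(V)$ gives their indices different first coordinates with probability at least $1/2$. A random element of $\mathrm{Aff}(V)^V$ then makes the bits $\chi_\alpha(\beta_1)$ independent. When $\chi_\alpha\ne0$, each value of its bit has probability at least $1/4$. Thus $\chi$ lands in $B$ with probability at least $1/32$. Averaging shows that such $\chi$ have total measure $O(\varepsilon^2)$.

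Also $\pi(1)\approx-1$. Outside a set of measure $O(\varepsilon^2)$, therefore, $\chi$ restricts to a point evaluation on the functions of $\alpha$. Hence there is a partition of unity $(p_\alpha)_{\alpha\in V}$ such that
\[\pi(f)\approx\tilde Z(f):=\textstyle\sum_\alpha(-1)^{f(\alpha)}p_\alpha\qquad\text{for all }f\colon V\to\F.\]
Put $\tilde X(f)=h\tilde Z(f)h^*$. For $v\in V$, write $\tilde Z_v=\tilde Z(\ell_v)$ and $\tilde X_v=\tilde X(\ell_v)$.

\textbf{Step 2: commutation relations.} For the linear generators $s$ in the first action, we have $y_s\tilde Z_vy_s^*\approx\tilde Z_{s^{-T}v}$ and $y_s\tilde X_vy_s^*\approx\tilde X_{sv}$ for all $v$. Consider the representations
\[\sigma(v')=\sum_v(-1)^{v\cdot v'}\tilde Z_v\tilde X_{v'}\tilde Z_v\otimes1_v,\qquad\sigma'(v')=\tilde X_{v'}\otimes1\]
of $V$ in $R\otimes B(\ell^2(V))$. Both are $O(\varepsilon)$-equivariant for the unitaries $y_s\otimes s^{-T}$. If $v'$ is the translation vector of a generator, then $\tilde X_{v'}\approx y_{v'}$, and so $\sigma(v')\approx\sigma'(v')$. By Lemma \ref{compare}, this holds for all $v'$. Subadditivity in $v$ now gives
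\[\tilde Z_v\tilde X_{v'}\approx(-1)^{v\cdot v'}\tilde X_{v'}\tilde Z_v\qquad(v,v'\in V).\]

\textbf{Step 3: conjugation.} Apply Theorem \ref{stab} to the map $\pm Z(\ell_v)X(\ell_{v'})\mapsto\pm\tilde Z_v\tilde X_{v'}$. After a change on a corner of trace $O(\varepsilon^2)$, the resulting representation sends $-1$ to $-1$. It then extends to a unital embedding of $B(\ell^2(V))$ into $R$, which is unitarily conjugate to the standard one. After conjugating, we have $\tilde Z_v\approx Z(\ell_v)$ and $\tilde X_v\approx X(\ell_v)$ for all $v$.

The contraction $t=\mathbb E_v\tilde Z_vZ(\ell_v)=\sum_\alpha p_\alpha1_\alpha$ satisfies $t\approx1$ and $\tilde Z(f)t=tZ(f)$ for every $f$. Hence $Z_i\approx\tilde Z(f_i)\approx Z(f_i)$. The same argument gives $X_i\approx X(f_i)$.
\end{proof}

\section{A system with a unique solution}\label{model}

Let $\Gamma=E(1,3,1)$, with coordinates $0,\dots,4$, and let $\kappa$ be its constant in Lemma \ref{T}. For $d=3r$, map $A$ onto $M_r(\F)$ as above. Keeping only the first row of the top block row and the first column of the last block column maps $\Gamma$ onto the matrices
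\[\begin{pmatrix}1&v^T&z\\0&g&v'\\0&0&1\end{pmatrix},\qquad g\in\GL_d(\F),\quad v,v'\in\F^d,\quad z\in\F.\]
Such a matrix acts on $\ell^2(\F^d)$ by $\delta_\alpha\mapsto(-1)^{z+v\cdot\alpha}\delta_{g\alpha+v'}$. This defines a representation $\Gamma\to\cG_0$, which we call \emph{standard}. It generates $\M_{2^d}$ and sends $e_{04}(1)$ to $-1$.

Fix $k$. To each program $\p$ we attach a theory $T(\p)$ of II$_1$ factors with unitary constants. Some of its axioms are called \emph{equations}. Each constant has type $Z$, type $X$, or both types. It also has a program that computes its intended value, in $\cG_Z$, $\cG_X$ or $\cG_0$ respectively, provided that $\p$ halts with output in $\cG_0^k$. We say that a finite set $S$ of words in the constants \emph{controls} $c$ to mean the axiom
\[\|[c,y]\|_2\le4\kappa\max_{s\in S}\|[s,y]\|_2\qquad\text{for all contractions }y.\]
It implies that whatever commutes with $S$ commutes with $c$. By Lemma \ref{T}, it holds when $S$ consists of the generators of one representation of $\Gamma$, or of two commuting ones, and $c$ lies in the algebra they generate.

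Begin with constants $c_1,\dots,c_k$ of both types, whose intended values are the output of $\p$. At stage $j\ge1$, do the following.

\begin{enumerate}
\item[(i)] Add constants $\pi_j(s)$ of both types, for the generators $s$ of $\Gamma$. Their intended values form the standard representation in an algebra $\M_{2^{d_j}}$ containing all earlier intended values. Add the relators of $\Gamma$ and $\pi_j(e_{04}(1))=-1$ as equations. Require that $\pi_j$ control every earlier constant.

\item[(ii)] For each $i\le j$, add constants $F=F_{ij}$ and $F'=F'_{ij}$ of both types. The intended $F$ interchanges the first $d_i$ tensor factors with the $d_i$ factors following the first $d_j$. The intended $F'$ interchanges the latter block with the next $d_i$ factors. Write $\pi'=F\pi_iF$ and $\pi''=F'\pi'F'$. Add the equations
\[F^2=F'^2=1,\qquad FF'F=F'FF',\]
and equations saying that $\pi',\pi''$ commute with $\pi_j$ and that $F$ commutes with $\pi''$. Require that $(\pi_i,\pi')$ control $F$ and that $(\pi',\pi'')$ control $F'$. Finally, add the following \emph{moving axioms}: for every finite tuple $w$ of contractions, there are unitaries $t$ making the commutators of $t$ with $\pi_j$, and of $twt^*$ with $\pi'$ and $\pi''$, arbitrarily small on generators.

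\item[(iii)] List the group words of length at most $j$ in the existing constants of type $Z$, and likewise for type $X$. Apply Theorem \ref{test} to the program computing their intended values. Add constants for the auxiliary variables $b_1,\dots,b_l$, of alternating types. Their program searches for a solution as in Theorem \ref{test}(1). Add $\Sigma$, evaluated at the listed words and the new constants, to the equations. Add the axiom that, for every tuple satisfying $\Sigma$ with error less than $\delta$, the distance from its first part to the unitary orbit of the listed words is at most $1/10$. Distance here is the maximum of the $2$-norms.
\end{enumerate}

The theory $T(\p)$ is computably enumerable, uniformly in $\p$. \emph{If $\p$ halts with output in $\cG_0^k$, then $R$ with the intended values is a model of $T(\p)$.} For the moving axioms, approximate $w$ in a matrix subalgebra and let $t$ interchange the two blocks with unused ones. The axiom in (iii) is Theorem \ref{test}(2).

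\begin{prop}\label{consistent}
Let $G$ be a residually finite group with $k$ generators. For some $\p$, the theory $T(\p)$ has a countably saturated model in which $c_1,\dots,c_k$ generate $L(G)$.
\end{prop}

\begin{proof}
For $a\in\cG_0^k$ and $m\ge1$, let $\Phi(a,m)$ consist of the conditions $|\tau(w(c))-\tau(w(a))|\le1/m$ for all group words $w$ of length at most $m$. By Kleene's recursion theorem, there is a program $\p$ that searches for a pair $(a,m)$ such that $T(\p)\cup\Phi(a,m)$ has no model, and outputs $a$ if it finds one. If it did find one, then $R$ with the intended values would be a model. Hence $T(\p)\cup\Phi(a,m)$ has a model for every $(a,m)$.

Choose a finite quotient $Q$ of $G$ in which the nontrivial elements of length at most $m$ survive. Let $Q$ permute tensor factors indexed by $Q\times\{1,\dots,m\}$. This gives a tuple $a^{(m)}\in\cG_0^k$ on which these elements have trace at most $2^{-m}$. An ultraproduct of models of $T(\p)\cup\Phi(a^{(m)},m)$ has the required properties.
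\end{proof}

Fix such a program $\p$. In a model $\cM$, let $N_0$ be the von Neumann algebra generated by the constants. The constants themselves form a solution $\iota$ of the equations.

If $\cM$ is countably saturated, then every countable subset commutes with a unital copy of $R$. Indeed, by the moving axioms it commutes with a conjugate of $\pi'$. The elements $\pi'(e_{01}(1))$ and $\pi'(e_{14}(1))$ are anticommuting self-adjoint unitaries. This gives a copy of $\M_2$, and we iterate.

\begin{prop}\label{unique}
In a countably saturated model $\cM$ of $T(\p)$, any two solutions of the equations are unitarily conjugate. Moreover, $N_0'\cap\cM$ is a factor.
\end{prop}

\begin{proof}
Let $\rho$ be a solution. By (iii) and saturation, there is a unitary $u$ with
\[\|\rho(g)-u\iota(g)u^*\|_2\le1/10\]
for every group word $g$ in the constants of type $Z$, and for every such word of type $X$. Take the element of least norm in the closed convex hull of the $\rho(g)u\iota(g)^*$, with $g$ of type $Z$. It is within $1/10$ of $u$ and intertwines $\iota$ with $\rho$ on the constants of type $Z$. Its polar part $v_Z$ does the same, and has support of trace at least $0.99$. Define $v_X$ in the same way.

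The element $b=v_X^*v_Z$ commutes with every $\pi_j$, since these constants have both types. By (i), it commutes with $N_0$. Its spectral projection
\[e=1_{\{1\}}(b^*b)=v_Z^*(v_Zv_Z^*\wedge v_Xv_X^*)v_Z\]
has trace at least $0.98$. The partial isometry $v_Ze=v_Xbe$ intertwines all the constants. Two projections of trace at least $0.98$ are not orthogonal, so any two solutions $\rho,\rho'$ have a nonzero intertwiner.

Now let $p,p'$ be nonzero projections commuting with $\rho,\rho'$ respectively. Using a commuting copy of $R$, shrink both to the same trace $1/m$. Choose $s_1,\dots,s_m$ with $s_i^*s_i=p$ and $\sum s_is_i^*=1$, and likewise $s_i'$ for $p'$. Then $\sum s_i\rho s_i^*$ and $\sum s_i'\rho's_i'^*$ are solutions, so they have a nonzero intertwiner $v$. Some $s_j'^*vs_i$ is a nonzero intertwiner from $\rho$ to $\rho'$ in $p'\cM p$.

It follows that a maximal intertwining partial isometry is unitary. The case $\rho=\rho'=\iota$ shows that $p'(N_0'\cap\cM)p\ne0$ for all nonzero projections $p,p'\in N_0'\cap\cM$. So this algebra is a factor.
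\end{proof}

\section{The Jung property}\label{jung}

Fix a model $\cM$ from Proposition \ref{consistent}. All embeddings of $N_0$ into $N_0^\cU$ are conjugate in $\cM^\cU$, but the conjugating unitaries need not belong to $N_0^\cU$. We adjoin enough of them, choosing them canonically. Put
\[\cM_j=(\pi_j(\Gamma)'\cap\cM)'\cap\cM.\]
By (i), these algebras increase, and each constant belongs to one of them.

\begin{dfn}
A separable von Neumann algebra $N$ with $N_0\subset N\subset\cM$ is \emph{admissible} if it is generated by the algebras $N\cap\cM_j$, and the inclusion is the only embedding of $N$ into $\cM$ that fixes $N_0$ pointwise.
\end{dfn}

The algebra $N_0$ is admissible, as is the closure of the union of an increasing sequence of admissible algebras. Below, elements of $\cM$ act diagonally on $\M_2(\cM)$. The next lemma is a standard use of Christensen's near inclusion method \cite{Chr}.

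\begin{lem}\label{near}
Let $B\subset\cM$ be a von Neumann subalgebra. Let $\sigma$ be a unitary representation of $\Gamma$ in $\cM$ whose generators are within $\varepsilon$ of $B$. Then there are a projection $q\in\M_2(B)$, a unitary representation $\theta$ of $\Gamma$ in $q\M_2(B)q$, and $w\in\M_2(\cM)$ such that
\[\theta(g)w=w\sigma(g)\ \ (g\in\Gamma),\qquad q\approx w\approx1\oplus0,\qquad\theta(s)\approx\sigma(s)\oplus0\]
for all generators $s$.
\end{lem}

\begin{proof}
Work in the basic construction $\langle\cM,e\rangle$ for $B\subset\cM$, with its trace $\Tr$ and the associated $2$-norm. We have $\|[\sigma(s),e]\|_{2,\Tr}\le2\varepsilon$. By Lemma \ref{T}, the closed convex hull of the conjugates of $e$ contains a $\sigma$-invariant element close to $e$. Its spectral projection $f$ for $[1/2,1]$ commutes with $\sigma$ and satisfies $f\approx e$.

By comparison, there is a central projection $z$ with $zf\precsim z(e\oplus e)$ and $(1-z)(e\oplus e)\precsim(1-z)f$. Then
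\[\Tr((1-z)e)\le\Tr((1-z)f)-\Tr((1-z)e)\le\|f-e\|_{2,\Tr}^2,\]
so we may replace $f$ by $zf$. The polar part of $ef$ now extends to a partial isometry $v\approx e\oplus0$ with $v^*v=f\oplus0$ and $q=vv^*\le e\oplus e$. The corner determined by $e\oplus e$ is $\M_2(B)$. Put $\theta(g)=v(\sigma(g)\oplus0)v^*$. Since $e\sigma(s)e=E_B(\sigma(s))e$, we have $\theta(s)\approx\sigma(s)\oplus0$ in $\M_2(\cM)$. Finally, apply Lemma \ref{T} to the vector $q(1\oplus0)$ and the representation $\xi\mapsto\theta(g)\xi\sigma(g)^*$. The vector of least norm in the closed convex hull of its orbit is the required $w$.
\end{proof}

The next lemma constructs the canonical element. One may think of it as the flip between $\pi'$ and the part of $\theta$ that is a copy of $\pi_i$.

\begin{lem}\label{flip}
Let $i\le j$, and let $F,F',\pi',\pi''$ be as in (ii). Let $\theta$ be a unitary representation of $\Gamma$ in a corner of $\M_2(\cM_j)$. Let $p$ be the join of the ranges of all $w\in\M_2(\cM)$ with $\theta(g)w=w\pi_i(g)$ for all $g$. There is exactly one partial isometry $Y\in\M_2(\cM)$ such that $\tau(YY^*)=\tau(p)$ and, for all $g\in\Gamma$,
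\begin{equation}\label{Y}
\theta(g)Y=Y\pi'(g),\qquad[Y,\pi''(g)]=0,\qquad F'YF'=YF'Y^*.
\end{equation}
It is self-adjoint, satisfies $Y^2=p$, and belongs to $\M_2(\cM_{j+1})$.
\end{lem}

\begin{proof}
A maximal family of nonzero intertwining partial isometries $w_\alpha$ with orthogonal ranges is countable, and its ranges sum to $p$. By the moving axioms and saturation, we can conjugate this family by a unitary commuting with $\pi_j$ so that it commutes with $\pi'$ and $\pi''$. That unitary commutes with $\cM_j$. So the new $w_\alpha$ are again intertwiners, and by comparing traces their ranges again sum to $p$.

By (ii), the $w_\alpha$ commute with $F'$. Each $w_\alpha^*w_\alpha$ commutes with $\pi_i$ and $\pi'$, hence with $F$. Thus
\[Y=\textstyle\sum_\alpha w_\alpha Fw_\alpha^*\]
is self-adjoint, has square $p$, and satisfies the first two equations in \eqref{Y}. For the third,
\[F'YF'=\textstyle\sum_\alpha w_\alpha F'FF'w_\alpha^*=\sum_\alpha w_\alpha FF'Fw_\alpha^*=YF'Y^*.\]

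Let $Y_1$ be another such partial isometry. Then $Y_1F$ intertwines $\pi_i$ with $\theta$, so $Y_1Y_1^*\le p$. The traces agree, so $Y_1Y_1^*=p$. The element $Y^*Y_1$ commutes with $\pi'$ and $\pi''$, hence with $F'$. Therefore
\[F'Y_1F'=Y_1F'Y_1^*=Y(Y^*Y_1)F'Y_1^*=YF'Y^*Y_1Y_1^*=F'YF',\]
and $Y_1=Y$. Conjugation by a unitary commuting with $\pi_{j+1}$ preserves the conditions on $Y$. So it fixes $Y$, which proves that $Y\in\M_2(\cM_{j+1})$.
\end{proof}

\begin{lem}\label{extend}
Let $N$ be admissible and let $i\le j$. Suppose that unitaries $x_s\in N\cap\cM_j$ and $u\in\cM$ satisfy $\|x_s-u\pi_i(s)u^*\|_2\le\varepsilon$ for the generators $s$ of $\Gamma$. Then some admissible algebra containing $N$ contains a unitary $v$ with $x_s\approx v\pi_i(s)v^*$ for all $s$.
\end{lem}

\begin{proof}
Apply Lemma \ref{near} with $B=N\cap\cM_j$ and $\sigma=u\pi_iu^*$, and then apply Lemma \ref{flip} to $\theta$. Let $\tilde N$ be generated by $N$ and the entries of $Y$. An embedding of $\tilde N$ into $\cM$ that fixes $N_0$ also fixes $N$. It therefore preserves the conditions determining $Y$, and so fixes $Y$. Thus $\tilde N$ is admissible.

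The element $wu$ intertwines $\pi_i$ with $\theta$, so $p$ lies between the range projection of $w$ and $q$. Hence $p\approx1\oplus0$. Since $Y=Y^*$ and $Y^2=p$, we get $Y\approx Y_{11}\oplus0$ and $Y_{11}^2\approx1$. The identity $\theta(s)YF=YF\pi_i(s)$ gives $x_sY_{11}F\approx Y_{11}F\pi_i(s)$. Let $v\in\tilde N$ be a unitary extending the polar part of $Y_{11}F$.
\end{proof}

\begin{thm}\label{main}
For every finitely generated residually finite group $G$, there is a separable McDuff II$_1$ factor $N\supset L(G)$ with the Jung property.
\end{thm}

\begin{proof}
For a subalgebra $B\supset N_0$ of $\cM$ and a tuple $x$ in $B$, put
\[d_B(x,\pi_i)=\inf_u\max_s\|x_s-u\pi_i(s)u^*\|_2,\]
where $u$ runs over the unitaries of $B$. We construct admissible algebras $N_0\subset N_1\subset\cdots$. To obtain $N_{m+1}$ from $N_m$, apply Lemma \ref{extend} successively for all $i\le j$, all $x$ in a countable dense set of unitary tuples in $N_m\cap\cM_j$, and all rational $\varepsilon>d_\cM(x,\pi_i)$. The algebra $N$ generated by the $N_m$ is admissible and contains $L(G)$. By density,
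\begin{equation}\label{orbit}
d_N(x,\pi_i)=O(d_\cM(x,\pi_i))
\end{equation}
for every $i$ and every unitary tuple $x$ in $N$.

Each $\cM_j$ commutes with $N_0'\cap\cM$, and hence so does $N$. The center of $N$ is therefore contained in the center of $N_0'\cap\cM$, which is trivial by Proposition \ref{unique}. The representation $F_{jj}\pi_jF_{jj}$ commutes with $\cM_j$ and contains two anticommuting self-adjoint unitaries. These form non-commuting central sequences in $N$ as $j\to\infty$. Thus $N$ is a McDuff II$_1$ factor.

Let $\rho\colon N\to N^\cU\subset\cM^\cU$ be an embedding. It sends the constants to a solution of the equations in the countably saturated model $\cM^\cU$. By Proposition \ref{unique}, it agrees on $N_0$ with $\operatorname{Ad}u$ for some unitary $u\in\cM^\cU$. The embedding $\operatorname{Ad}u^*\circ\rho$ fixes $N_0$. If it moved an element of $N$, then \L o\'s's theorem and the saturation of $\cM$ would give an embedding of $N$ into $\cM$ with the same two properties. This contradicts admissibility. So $\rho=\operatorname{Ad}u$ on all of $N$.

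Fix $i$. Applying \eqref{orbit} to unitary lifts of the $\rho(\pi_i(s))$ gives a unitary $v_i\in N^\cU$ with $\rho\circ\pi_i=v_i\pi_iv_i^*$. Then $v_i^*u$ commutes with $\pi_i$. By Lemma \ref{T}, it is represented by a sequence in $\pi_i(\Gamma)'\cap\cM$, so it commutes with $\cM_i$. Hence $\rho=\operatorname{Ad}v_i$ on $N\cap\cM_i$. These algebras increase and generate $N$. Countable saturation of $N^\cU$ now gives one unitary $v\in N^\cU$ with $\rho=\operatorname{Ad}v$ on $N$.
\end{proof}

\begin{cor}\label{maincor}
There are continuum many non-isomorphic separable non-amenable II$_1$ factors $N$ such that $N$ is self-tracially stable, any two embeddings of $N$ into $N^\cU$ are ucp-conjugate, and $\HOM(N,N^\cU)$ is a single point.
\end{cor}

\begin{proof}
Let $N$ have the Jung property. Every unital $*$-homomorphism $N\to N^\cU$ preserves the trace, so it has the form $x\mapsto(u_kxu_k^*)_\cU$ for unitaries $u_k\in N$. This gives all three properties.

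For an infinite set $S$ of primes, let $G_S$ be the image of $\EL_3(A)$ in $\prod_{r\in S}\GL_{3r}(\F)$, under the maps $A\to M_r(\F)$ used above. This is an infinite residually finite group with property (T). So a factor containing $L(G_S)$ is not amenable. For a prime $r$, the element $e_{12}(t_2t_1^rt_2)$ survives in $G_S$ exactly when $r\in S$.

We finish with a separability argument as in \cite{Oza}. If one separable factor contained $L(G_S)$ for uncountably many $S$, two of the resulting representations of $\EL_3(A)$ would be arbitrarily close on the generators. By Lemma \ref{T}, they would be within distance $1$ on every group element. However, they are at distance $\sqrt2$ on an element that survives in just one of the two groups. Thus Theorem \ref{main} yields continuum many isomorphism classes.
\end{proof}

\section{Concluding remarks}

By the theorem of \cite{AKE}, none of the factors in Corollary \ref{maincor} satisfies CEP. They arise from a compactness argument, and we have no explicit description of any of them. The construction uses the McDuff property to supply the commuting copies in Lemma \ref{flip}, so it leaves the following open.

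\begin{qu}
Is there a II$_1$ factor with the Jung property that is full, or that has property (T)?
\end{qu}

Residual finiteness was used only to approximate $L(G)$ by matrices to which Theorem \ref{test} applies.

\begin{qu}
Does every separable tracial von Neumann algebra satisfying CEP embed into a factor with the Jung property?
\end{qu}

\end{document}
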